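\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{Mainthm}[prop]{Main Theorem}
\newtheorem{Fthm}[prop]{Freedman's Theorem}
\newtheorem{Qthm}[prop]{Quinn's Theorem}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{examples}[prop]{Examples}
\def\ep{\varepsilon}
\def\real{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\zed{{\mathbb Z}}
\def\Int{\operatorname{int}}
\def\Sing{\operatorname{Sing}}
\begin{document}

\title{Sobolev homeomorphisms of $\real^4$ that cannot be smoothed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is a homeomorphism of the 4-ball that lies in $W^{1,p}$ for every $p<4$, as does its inverse, and has positive Jacobian almost everywhere, but is not a $W^{1,2}$ limit of diffeomorphisms or of piecewise linear homeomorphisms. This answers the Ball--Evans approximation problem negatively in dimension 4 for $2\le p<4$.
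\end{abstract}

\maketitle

\section{Introduction}

In nonlinear elasticity, a deformation of a body is modeled by an injective map of finite energy, typically a homeomorphism in a Sobolev space $W^{1,p}$. Both regularity theory and numerical analysis call for approximating such a map by smooth or piecewise linear maps that are still injective. Whether this is possible is known as the Ball--Evans problem. The answer is yes in the plane. In dimension 4 there are counterexamples for $p<2$, but they rely on a change of sign of the Jacobian, which cannot occur when $p>2$.

In this paper we obtain counterexamples throughout the range $2\le p<4$, from an obstruction of a different kind. Gompf \cite{G2} showed that a 2-sphere in $\complex^2$ acquires a Stein neighborhood if one replaces a 2-handle by a suitable Casson handle, and that the replacement is induced by a homeomorphism of the ambient space. The new sphere has no smooth spheres near it, so this homeomorphism cannot be smoothed. However, it comes from Freedman theory, and carries no estimates at all. Our main work is to show that none are needed: \emph{every} compactly supported homeomorphism of $\real^4$ can be perturbed so that it and its inverse lie in $W^{1,p}$ for all $p<4$. The same Casson handle construction is the basis of this second step.

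\section{Sobolev homeomorphisms and when they can be smoothed}

Let $\Omega\subset\real^n$ be a bounded open set. We call a map $\Omega\to\real^n$ a \emph{regular embedding} if it is either a $C^1$ diffeomorphism onto its image, or is injective and affine on each simplex of a locally finite triangulation of $\Omega$. The following question was publicized by Ball \cite{B1}, \cite{B2}, who credits it to Evans.

\begin{question}\label{Q}
If $f\in W^{1,p}(\Omega,\real^n)$ is a homeomorphism onto its image, $1\le p<\infty$, is it a limit in $W^{1,p}$ of regular embeddings?
\end{question}

For $n=2$ the answer is yes, by Iwaniec, Kovalev and Onninen \cite{IKO} when $p>1$ and by Hencl and Pratelli \cite{HP} when $p=1$. The first counterexample, for $n\ge4$ and $p=1$, was found by Hencl and Vejnar \cite{HV}. Campbell, Hencl and Tengvall extended it as follows.

\begin{thm}\label{CHT}
{\rm \cite{CHT}.} For $n\ge4$ and $1\le p<[n/2]$, there is a $W^{1,p}$ homeomorphism of the $n$-cube into $\real^n$ whose Jacobian takes both signs on sets of positive measure. It is therefore not a $W^{1,p}$ limit of regular embeddings.
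\end{thm}

\noindent
The method can go essentially no further. Hencl and Mal\'y \cite{HM} proved that the Jacobian cannot change sign when $p>[n/2]$. (See \cite{GH} for the borderline exponent, and \cite{H} for a survey.) To our knowledge, Question~\ref{Q} in dimension 4 has remained open for every $p\ge2$. It has long been known that some homeomorphisms in this dimension cannot even be approximated uniformly, as a consequence of the work of Freedman and Donaldson (see \cite{DS}). This does not by itself bear on the question, since those homeomorphisms are not known to have weak derivatives.

Define the \emph{singular set} $\Sing\varphi$ of a homeomorphism $\varphi$ between smooth manifolds to be the closed set of points at which it is not a local $C^\infty$ diffeomorphism.

\begin{Mainthm}\label{Main}
Every nonempty, bounded, open $\Omega\subset\real^4$ has a self-homeomorphism $f$, equal to the identity outside a compact subset, with the following properties.
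\begin{itemize}
\item[(a)] Both $f$ and $f^{-1}$ lie in $W^{1,p}$ for every $p<4$, and their singular sets have measure zero. In particular, their Jacobians are positive almost everywhere.
\item[(b)] No sequence of regular embeddings converges to $f$ in $W^{1,2}$.
\item[(c)] For $p>2$, no sequence of regular embeddings that is bounded in $W^{1,p}$ converges to $f$ in $L^1$.
\end{itemize}
\end{Mainthm}

\noindent
No condition is placed on the images or boundary values of the approximating maps. Together with Theorem~\ref{CHT}, this gives:

\begin{cor}
In dimension 4, Question~\ref{Q} has a negative answer for every $p$ with $1\le p<4$.
\end{cor}

\noindent
We do not decide the case $p\ge4$, and we say nothing about dimension 3. The regularity in (a) comes from a general theorem.

\begin{thm}\label{dense}
Let $\varphi:X\to Y$ be a homeomorphism between Riemannian 4-manifolds without boundary. Suppose that $\Sing\varphi$ lies in an open set $O$ with compact closure, and choose $\ep>0$. Then there is a homeomorphism $f:X\to Y$, agreeing with $\varphi$ outside $O$ and everywhere within $\ep$ of it, such that $f$ and $f^{-1}$ lie in $W^{1,p}_{\rm loc}$ for all $p<4$ and have singular sets of measure zero.
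\end{thm}

\begin{examples}
(a) If $X$ is closed, we may take $O=X$. Thus any two homeomorphic closed, smooth 4-manifolds are related by a homeomorphism that lies, with its inverse, in $W^{1,p}$ for all $p<4$. By contrast, Donaldson and Sullivan \cite{DS} showed that they need not be related by a quasiconformal homeomorphism.

(b) Fix $2<p<4$ and $f$ as in Theorem~\ref{Main}, and consider the energy
$$I_\lambda(g)=\int_\Omega\big(|Dg|^p+\lambda|g-f|\big).$$
The value $I_\lambda(f)$ is finite and independent of $\lambda$. By (c), the infimum of $I_\lambda$ over regular embeddings tends to infinity with $\lambda$. For large $\lambda$ there is therefore a Lavrentiev gap: minimizing over diffeomorphisms, or over injective piecewise linear maps, misses the infimum over Sobolev homeomorphisms with positive Jacobian.
\end{examples}

Section~3 collects what we need about Casson towers. In Section~4 we find an open set of homeomorphisms that cannot be approximated. Theorem~\ref{dense} has a topological part (Section~5) and an analytic part (Section~6), and the proofs are assembled in Section~7.

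\section{Casson towers}

A \emph{kinky handle} is a regular neighborhood of a generically immersed disk in a 4-manifold. Its boundary contains a standard framed link, along which attaching 2-handles turns it back into a 2-handle. Attaching kinky handles there instead, and repeating, produces \emph{Casson towers} $T_1\subset T_2\subset\cdots$. Their union, with all boundary removed except the interior of the first attaching region, is a \emph{Casson handle} \cite{C}. We refer to \cite[Section~5]{G2} for an exposition. If we forget the attaching region, each $T_m$ is a \emph{1-handlebody}, that is, a smooth regular neighborhood of a finite graph (see e.g.\ \cite[Section~2]{G3}).

We quote two theorems. Throughout, $D=D^2\times\{0\}$ denotes the core of the open 2-handle $D^2\times\real^2$. A self-homeomorphism of $D^j\times\real^{4-j}$ will be called \emph{interior} if it is the identity outside a compact subset of the interior.

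\begin{Fthm}\label{Freedman}
{\rm (a) \cite{F}.} Every Casson handle is homeomorphic to $D^2\times\real^2$, with its attaching circle corresponding to $\partial D$.

{\rm (b) \cite{FQ}, \cite{CP}.} A locally flat, properly embedded disk in $B^4$, with unknotted boundary and with complement having fundamental group $\zed$, is topologically ambiently isotopic rel $\partial B^4$ to the standard disk.
\end{Fthm}

\begin{Qthm}\label{Quinn}
{\rm \cite[2.2.2]{Q}, \cite[8.1]{FQ}.} Let $\psi:D^j\times\real^{4-j}\to V$ be a homeomorphism onto a smooth manifold that is a diffeomorphism near the boundary. For $j=0,1$, there is an interior homeomorphism $\theta$ such that $\psi\theta$ is a diffeomorphism near $D^j\times\{0\}$. For $j=2$, the same holds with $D$ replaced by a disk obtained from it by finger moves.
\end{Qthm}

Call a smooth Casson tower in $D^2\times\real^2$, attached along $\partial D$, \emph{unknotted} if 2-handles can be attached to its top stage, along the standard link and inside $D^2\times\real^2$, so that the result is smoothly ambiently isotopic to a closed tubular neighborhood of $D$. The next two statements are extracted from Gompf's proof of \cite[Theorem~5.2]{G2}, which sharpens a construction of Quinn. We include the arguments since we need to stop at a finite stage.

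\begin{lem}\label{core}
Let $T_1\subset T_2\subset\cdots$ be unknotted towers in $D^2\times\real^2$ forming a Casson handle $CH$. Then for some $m$, there is an interior homeomorphism $\alpha$ sending $D$ into the interior of $T_m$ (taken relative to $D^2\times\real^2$).
\end{lem}

\begin{proof}
By Theorem~\ref{Freedman}(a), $CH$ contains a flat disk $\Delta$ bounded by $\partial D$, with $\pi_1(CH-\Delta)\cong\zed$. By uniqueness of collars, we may assume that $\Delta$ agrees with $D$ near the boundary. Since $\Delta$ is compact, it lies in the interior of some $T_m$. Now $D^2\times\real^2$ is obtained from $T_m$ by adding 2-handles and an open collar, so every loop in the complement of $\Delta$ can be homotoped there into $\Int T_m-\Delta\subset CH-\Delta$. Hence the complement of $\Delta$ has cyclic fundamental group, which is $\zed$ by duality. Apply Theorem~\ref{Freedman}(b) in a ball $D'\times D''$, where $D'\subset\Int D^2$ and $D''\subset\real^2$ are round disks so large that $\Delta$ agrees with $D$ outside a compact subset of $\Int(D'\times D'')$.
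\end{proof}

\begin{prop}\label{handle}
Let $\psi:D^2\times\real^2\to V$ be as in Theorem~\ref{Quinn}. Then there are interior homeomorphisms $\theta,\alpha$ and a smooth 1-handlebody $T\subset D^2\times\real^2$, such that $\alpha(D)\subset T$ and $\psi\theta$ is a diffeomorphism near $T$.
\end{prop}

\begin{proof}
Theorem~\ref{Quinn} makes $\psi$ a diffeomorphism near a kinky handle $T_1$, whose core comes from $D$ by finger moves. (We may assume there is at least one.) Finger moves on $D$ are isotopic to a standard model, so $T_1$ is unknotted \cite[proof of Theorem~5.2]{G2}. The new homeomorphism is a diffeomorphism near the attaching regions of the 2-handles exhibiting this, so we can repeat the construction inside each of them without disturbing $T_1$. Inductively, we obtain unknotted towers $T_m$ and interior homeomorphisms $\theta_m$ with $\psi\theta_m$ a diffeomorphism near $T_m$. Take $m$ and $\alpha$ from Lemma~\ref{core}, and set $T=T_m$, $\theta=\theta_m$.
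\end{proof}

\section{An unsmoothable sphere}

Let $S$ be the unit sphere in $\real^3\subset\real^4\subset S^4$. Write a tubular neighborhood $S^2\times D^2$ of it as $B^4\cup h$, where $h$ is a 2-handle whose core lies in $S$. The rest of $S^4$ is a copy of $S^1\times B^3$, whose central circle $\ell$ links $S$ once. We may assume $\ell\subset\real^4$.

\begin{prop}\label{barrier}
There are a compactly supported homeomorphism $\varphi_0$ of $\real^4$ and a compact set $Z\subset\real^4$ containing $\ell$, such that
\begin{itemize}
\item[(i)] $Z$ is a Lipschitz image of a compact surface,
\item[(ii)] $\varphi_0(S)$ misses $Z$ and has linking number $\pm1$ with $\ell$,
\item[(iii)] every smoothly embedded 2-sphere in $\real^4-Z$ has linking number 0 with $\ell$.
\end{itemize}
\end{prop}

\begin{proof}
Let $CH\subset h$ be the standard embedding of the Casson handle with a single positive kink at each stage. Thus $h$ is obtained from each of the towers $T_m$ by attaching one 2-handle. The manifold $U=\Int(B^4\cup CH)$ admits a Stein structure (\cite{G1}, \cite[Example~6.1(a)]{G2}); the kinks remove the framing obstruction to Eliashberg's construction \cite{E}. A smoothly embedded, homologically essential sphere in a Stein surface has self-intersection number at most $-2$ \cite{LM}. Since $U\subset S^2\times D^2$ has trivial intersection form, every smooth sphere in $U$ is nullhomologous there, so it does not link $\ell$.

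Apply Lemma~\ref{core} in an open handle slightly thicker than $h$, and extend $\alpha$ by the identity to obtain $\varphi_0$. Then $\varphi_0(S)$ lies in the interior of $N=B^4\cup T_m$ for some $m$. It still links $\ell$ once, since $\varphi_0$ is supported in a ball missing $\ell$.

The manifold $S^4-\Int N$ consists of $S^1\times B^3$ and the remaining 2-handle of $h$, turned upside down. Let $Z$ be its spine: the union of $\ell$, the core of this inverted handle, and the track of its attaching circle under the radial retraction of $S^1\times B^3$ to $\ell$. We can arrange that $\infty\notin Z$. Now (i) and (ii) are clear. The complement $S^4-Z$ is $N$ with an open collar attached, so any smooth sphere in it can be isotoped, missing $Z$, into $\Int N\subset U$. This proves (iii).
\end{proof}

The point of having a 2-dimensional barrier $Z$ is that a surface of small area can be moved off it. This lets us reach the exponent $p=2$, for which convergence on surfaces need not be uniform. (Testing Sobolev maps by linking numbers of generic spheres is also the method of \cite{HM}.) Fix an open ball $\Omega$ containing $S$ and the support of $\varphi_0$.

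\begin{prop}\label{obstruct}
Suppose $f\in W^{1,2}(\Omega,\real^4)$ is continuous and sufficiently uniformly close to $\varphi_0$. Then $f$ satisfies (b) and (c) of Theorem~\ref{Main}.
\end{prop}

\begin{proof}
Approximate $S$ by the boundary $S_0$ of a convex polyhedron in $\real^3$. If $S_0$ is close to $S$ and $f$ is close to $\varphi_0$, then for all sufficiently small $y\in\real^4$, the map $f|(S_0+y)$ misses $Z$ and links $\ell$ once.

Suppose that regular embeddings $g_j$ violate (b) or (c). We claim that after passing to a subsequence, there is a translate $\Sigma=S_0+y$ on which $g_j\to f$ in measure and the functions $|Dg_j|^2$ are uniformly integrable. In case (b), Fubini's Theorem gives a subsequence for which $g_j\to f$ and $Dg_j\to Df$ in $L^2(S_0+y)$ for almost all $y$. In case (c), we first arrange $g_j\to f$ in $L^1(S_0+y)$ for almost all $y$. Fatou's Lemma then gives such a $y$ and a further subsequence with $Dg_j$ bounded in $L^p(S_0+y)$, and H\"older's inequality proves the claim. (For almost all $y$, each $g_j$ is differentiable almost everywhere on $\Sigma$. It is also Lipschitz there.)

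Choose $\delta>0$ so that $f(\Sigma)$ has distance more than $4\delta$ from $Z$, and a Lipschitz map $u:\Sigma\to\real^4$ within $\delta$ of $f$. The area of
$$E_j=\{x\in\Sigma: |g_j(x)-u(x)|>2\delta\}$$
tends to 0, and hence so does $\ep_j=\int_{E_j}(1+|Dg_j|^2)$. For $x\notin E_j$, the segment from $u(x)$ to $g_j(x)$ stays more than $\delta$ away from $Z$. We now discard two sets of vectors $v$ from the ball $|v|<\delta$. The constants $C$ and $R$ below are independent of $j$.

First, suppose that $g_j(\Sigma)$ meets $Z+v$. Then $v=g_j(x)-z$ with $x\in E_j$ and $z\in Z$. By the area formula and Proposition~\ref{barrier}(i), these $v$ form a set of measure at most $C\ep_j$.

Second, suppose that the linear homotopy from $u$ to $g_j|\Sigma$ meets $\ell+v$. Then
$$v=u(x)+s\,\frac{g_j(x)-u(x)}{|g_j(x)-u(x)|}-z$$
for some $x\in E_j$, $z\in\ell$ and $0\le s\le R$, since $u$, $\ell$ and $v$ are bounded. The Jacobian of the right side with respect to $(x,s,z)$ is at most $C(1+|Dg_j(x)|^2)$, so these $v$ also form a set of measure at most $C\ep_j$.

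For large $j$, some $v$ remains. The embedded sphere $g_j(\Sigma)-v$ then misses $Z$. It has the same linking number with $\ell$ as $u-v$, hence as $f|\Sigma$, namely $\pm1$. Finally, it can be smoothed by an arbitrarily small isotopy. If $g_j$ is a $C^1$ diffeomorphism, round the corners of $\Sigma$ and approximate in $C^1$. If $g_j$ is piecewise linear, the sphere is PL locally flat, so it can be smoothed by \cite{W}. This contradicts Proposition~\ref{barrier}(iii).
\end{proof}

\section{Two clusters of balls}

For the next two sections, $\varphi:X\to Y$ is a homeomorphism of Riemannian 4-manifolds with compact singular set, and $O$ is an open neighborhood of $\Sing\varphi$ with compact closure. A \emph{$\delta$-modification of $\varphi$ in $O$} is a homeomorphism $\varphi'$ agreeing with $\varphi$ outside a compact subset of $O$, such that $\varphi'$ and $(\varphi')^{-1}$ are within $\delta$ of $\varphi$ and $\varphi^{-1}$, respectively. Then $\varphi'(O)=\varphi(O)$ and $\Sing\varphi'\subset O$. The definition is symmetric under passing to inverses.

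A \emph{cluster} is a finite disjoint union of topologically embedded closed 4-balls. It is \emph{smooth} if each ball is a smoothly embedded copy of the standard $B^4$. One cannot expect to confine the singular set to a single smooth cluster, since $X$ and $Y$ would then differ at most by connected sums with homotopy spheres. We will show that two clusters suffice, one smooth in $X$ and the other smooth in $Y$.

\begin{thm}\label{balls}
For every $\delta>0$, there are a $\delta$-modification $\varphi'$ of $\varphi$ in $O$ and smooth clusters $P\subset O$, $Q\subset\varphi(O)$ with
$$\Sing\varphi'\subset\Int P\cup(\varphi')^{-1}(\Int Q).$$
We can arrange each ball of $P$, $Q$, $\varphi'(P)$ and $(\varphi')^{-1}(Q)$ to have diameter less than $\delta$, and these four sets to have total volume less than $\delta$.
\end{thm}

Smooth balls will come from the following remark. In a simply connected smooth 4-manifold, every smoothly embedded compact 1-handlebody (not necessarily connected) lies in the interior of a smooth ball. Indeed, homotopy implies isotopy for graphs in dimension 4, so a smooth ambient isotopy moves the core graph, and then its regular neighborhood, into a coordinate ball.

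\begin{lem}\label{skeleton}
For every $\delta>0$, there is a smooth triangulation of $X$ with mesh less than $\delta$ and 2-skeleton $K$, for which either of the following can be achieved by a $\delta$-modification $\varphi'$ in $O$.
\begin{itemize}
\item[(a)] $\Sing\varphi'$ misses $\alpha(K)$, for some homeomorphism $\alpha$ of $X$ moving points less than $\delta$.
\item[(b)] $\varphi'(K\cap\Sing\varphi')$ lies in the interior of a smooth cluster in $\varphi(O)$ whose balls have diameter less than $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
We work in three rounds, on the vertices, edges and triangles that meet the current singular set. In each round we precompose with a homeomorphism supported in disjoint thin handles around these simplices. The result is therefore a $\delta$-modification in $O$ if the mesh is small enough.

Theorem~\ref{Quinn} with $j=0$ and then $j=1$ makes $\varphi$ a diffeomorphism near the 1-skeleton. Each triangle now meets the singular set inside the interior of a smooth subdisk. Thicken these subdisks to open 2-handles that meet $K$ only in their cores, and are so thin that $\varphi$ is a diffeomorphism near their attaching regions. By lengthening the handles slightly, we enclose them in disjoint open 4-cells. Apply Proposition~\ref{handle} in each handle, and extend $\theta$ and $\alpha$ by the identity.

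The map $\varphi\theta$ satisfies (a). For (b), use $\varphi'=\varphi\theta\alpha$ instead. Its singular set meets $K$ only in the cores, and it sends each core into $\varphi\theta(T)$. This is a smooth 1-handlebody in $Y$, contained in the image of the corresponding open 4-cell. By the above remark, it lies in the interior of a smooth ball there.
\end{proof}

Part (a) will provide two topological clusters. Part (b) lets us smooth either one without spoiling the other.

\begin{lem}\label{side}
Suppose $\Sing\varphi\subset\Int U\cup\varphi^{-1}(\Int V)$ for clusters $U\subset O$ and $V\subset\varphi(O)$. For every $\delta>0$, there are a $\delta$-modification $\varphi'$ in $O$, a smooth cluster $P\subset U$ and a cluster $V'\subset\varphi(O)$ such that
$$\Sing\varphi'\subset\Int P\cup(\varphi')^{-1}(\Int V').$$
Each ball of $V'$ is either smooth with diameter less than $\delta$, or is the image of a ball of $V$ under a diffeomorphism moving points less than $\delta$. In particular, $V'$ is smooth if $V$ is.
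\end{lem}

\begin{proof}
Choose a compact $V_0\subset\Int V$ and an open neighborhood $O'\subset O$ of $\Sing\varphi$ whose closure lies in $\Int U\cup\varphi^{-1}(\Int V_0)$. Then $U_0=\overline{O'}-\varphi^{-1}(\Int V_0)$ is a compact subset of $\Int U$. Decrease $\delta$ so that the $3\delta$-neighborhoods of $U_0$, $V_0$ and $V$ lie in $\Int U$, $\Int V$ and $\varphi(O)$, respectively. Apply Lemma~\ref{skeleton}(b) in $O'$, obtaining $K$, $\varphi'$ and a smooth cluster $W\subset\varphi(O')$.

The compact set
$$E=(U_0\cap\Sing\varphi')-(\varphi')^{-1}(\Int W)$$
misses $K$. Let $\Gamma$ be the graph in the barycentric subdivision spanned by the barycenters of the 3- and 4-simplices meeting $E$. Then $E$ lies in the open star of $\Gamma$, hence in a regular neighborhood of $\Gamma$, which we may take to be smooth \cite{Hi}. This is a 1-handlebody in $\Int U$. Since the components of $\Int U$ are simply connected, $E$ lies in the interior of a smooth cluster $P\subset\Int U$.

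Every point of $\Sing\varphi'-\Int P$ is now sent by $\varphi'$ either into $\Int W$ or to within $\delta$ of $V_0$. It remains to merge $W$ with $V$. Let $\beta$ be a diffeomorphism of $Y$ that shrinks each ball of $W$ into a tiny neighborhood of one of its interior points, so that $\beta(W)$ misses the nowhere dense set $\partial V$. We take $\beta$ to be supported in disjoint balls slightly larger than those of $W$, so that it moves points less than $\delta$. Each ball of $W$ is then either contained in $\Int\beta^{-1}(V)$ or disjoint from $\beta^{-1}(V)$. Let $V'$ consist of $\beta^{-1}(V)$ and the balls of the second kind. Its interior contains $\Int W$ and the $\delta$-neighborhood of $V_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{balls}]
All modifications in this proof can be made as small as we wish. We first deal with volume. In each 4-simplex of a fine triangulation that meets the singular set, use Theorem~\ref{Quinn} to make $\varphi$ a diffeomorphism near an interior point. Precompose with a diffeomorphism, supported inside the simplex, that compresses almost all of its volume into this neighborhood. The singular set then has an open neighborhood in $O$ of arbitrarily small volume. Within the image of that neighborhood, do the same for $\varphi^{-1}$. After shrinking $O$, we may thus assume that $O$ and $\varphi(O)$ each have volume less than $\delta/4$.

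Next apply Lemma~\ref{skeleton}(a) in a neighborhood of the singular set with closure in $O$, and rename the result $\varphi$. The complement of $K$ is covered by two families of open 4-cells, namely the open stars in the barycentric subdivision of the barycenters of 4-simplices, and those of the barycenters of 3-simplices. The cells within each family are disjoint. Finitely many of them cover the compact set $\alpha^{-1}(\Sing\varphi)$. Shrinking these to closed balls and applying $\alpha$, and also applying $\varphi$ to the second family, we obtain clusters $U\subset O$ and $V\subset\varphi(O)$ as in Lemma~\ref{side}, with balls of arbitrarily small diameter.

Lemma~\ref{side} now makes the cluster in $X$ smooth. Applying it again, to the inverse homeomorphism, makes the cluster in $Y$ smooth while keeping the one in $X$ smooth. All the balls remain as small as we wish, and so do their images and preimages, by uniform continuity of the original $\varphi$ and $\varphi^{-1}$.
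\end{proof}

\section{Squeezing}

There are two ways of making the $p$-energy of a complicated piece of a map small. One can shrink its image or, when $p<4$, shrink its domain. Both are familiar in the theory of Sobolev maps (compare \cite{P}, \cite{Be}). Theorem~\ref{balls} was designed so that one or the other is available at every singular point. To speak of Sobolev maps between $X$ and $Y$, we embed both manifolds in Euclidean space. All maps being compared will agree outside a fixed compact set, over which norms are taken.

Fix a continuous $\lambda_0:[0,2]\to[0,2]$ that vanishes on $[0,1]$ and is smooth on $[1,2]$, with $1\le\lambda_0'\le3$ there, $\lambda_0(t)=3(t-1)$ just to the right of 1, and $\lambda_0(t)=t$ near 2. For small $r>0$, choose a smooth $\lambda_r$ with
$$\lambda_r(t)=rt\ \text{ for } t\le1,\qquad \lambda_r(t)=\lambda_0(t)\ \text{ for } t\ge1+r,\qquad r\le\lambda_r'\le3.$$
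Given a smooth cluster $P\subset X$, choose a slightly larger one $P^+$, and parametrize each of its balls by $\{|z|\le2\}$ so that $P$ corresponds to $\{|z|\le1\}$. The \emph{squeeze} $a_r:X\to X$ is given by $z\mapsto\lambda_r(|z|)z/|z|$ on these balls, and is the identity elsewhere. It is a diffeomorphism for $r>0$. The map $a_0$ collapses each ball of $P$ to its center, and has a smooth inverse $a_0^{-1}$ defined away from the centers. Let $\rho$ equal $|z|$ on $P^+$ and 2 elsewhere. Since the radial and tangential stretch factors of $a_r$ are $\lambda_r'(t)$ and $\lambda_r(t)/t$, there is a constant $C$ independent of $r$ such that
\begin{equation}\label{bounds}
|Da_r|\le C,\qquad |Da_r|\le Cr\ \text{ on } P,\qquad |Da_r^{-1}|\le\frac{C}{\max(\rho,r)}.
\end{equation}
Furthermore, $a_r^{-1}=a_0^{-1}$ where $\rho\ge3r$. We write $b_r:Y\to Y$ for the squeeze associated to a smooth cluster $Q\subset Y$.

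\begin{lem}\label{squeeze}
Let $P\subset X$ and $Q\subset Y$ be smooth clusters, and let $O'$ be an open neighborhood of $\Sing\varphi$ whose closure lies in $\Int P\cup\varphi^{-1}(\Int Q)$. Let $1\le p<4$.
\begin{itemize}
\item[(a)] The (discontinuous) map $G=b_0\varphi a_0^{-1}$ lies in $W^{1,p}_{\rm loc}$.
\item[(b)] Suppose $g\in W^{1,p}_{\rm loc}(X,Y)$ agrees with $\varphi$ outside $O'$ and maps $O'$ into $\varphi(O')$. Suppose also that for almost every $y\in O'-P$, the points $g(y)$ and $\varphi(y)$ lie in the same ball of $Q$. Then $b_rga_r^{-1}\to G$ in $W^{1,p}$ as $r\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Near each point of $X-\Int P$, either $\varphi$ is smooth or $b_0\varphi$ is constant. Hence $G$ is locally Lipschitz away from the centers of $P$, with $|DG|\le C/\rho$ on compact sets. Since $1/\rho$ is locally in $L^p$ and points are removable, (a) follows.

For (b), write $g_r=b_rga_r^{-1}$. The hypotheses say that $b_0g=b_0\varphi$ almost everywhere outside $P$, so $g_r\to G$ boundedly almost everywhere. To control derivatives, we split $X$ into three regions.

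On $a_r(P)$, the domain has been shrunk. By \eqref{bounds} and a change of variables,
$$\int_{a_r(P)}|Dg_r|^p\le Cr^{4-p}\int_P|Dg|^p\longrightarrow0.$$

On $a_r(O'-P)$, the image has been shrunk. Since $|Db_r|\le Cr$ on $Q$ and the Jacobian of $a_r$ is bounded,
$$\int_{a_r(O'-P)}|Dg_r|^p\le C\int_{O'-P}\big(r\,|Da_r^{-1}(a_r(y))|\big)^p\,|Dg(y)|^p\,dy.$$
The factor in parentheses is bounded by \eqref{bounds}, and tends to 0 for each $y\notin P$. Thus this integral also tends to 0.

On the remaining region $X_r=a_r(X-O'-P)$, we have $Dg_r=D(b_r\varphi a_r^{-1})$ almost everywhere. Since $\varphi$ is smooth near the closed set $X-O'$, this derivative is bounded by $C/\rho$. Extend it by zero outside $X_r$. By dominated convergence, it now suffices to show that the extension tends to $DG$ almost everywhere. If $x$ is not a center, then $a_r^{-1}=a_0^{-1}$ near $x$ for small $r$. Put $y=a_0^{-1}(x)\notin P$. If $y\in O'$, then $x\notin X_r$ for small $r$, and $DG(x)=0$ because $\varphi(y)\in\Int Q$. If $y\notin O'$, then $x\in X_r$ for small $r$, and $Db_r\to Db_0$ at $\varphi(y)$ unless $\varphi(y)\in\partial Q$. The exceptional $x$ form a null set, since $\varphi a_0^{-1}$ is a diffeomorphism near them.
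\end{proof}

\section{Proof of Main Theorem~\ref{Main}}

We first prove Theorem~\ref{dense}, by applying Theorem~\ref{balls} infinitely often. We have no control over the complexity of stage $k+1$, so we must see it before deciding how hard to squeeze at stage $k$. On the other hand, stage $k+1$ must be small enough, as measured after this squeeze, to make the limit a homeomorphism. The first inequality of \eqref{bounds} prevents circularity, since it holds uniformly in $r$. Accordingly, we construct all the stages first and choose the squeezing parameters afterwards.

\smallskip
\emph{The stages.} Set $\psi_0=\varphi$, $O_1=O$, $\Lambda_0=1$ and $\delta_1=\ep/12$. Suppose we have a homeomorphism $\psi_{k-1}$, an open neighborhood $O_k$ of its singular set, and $\delta_k>0$. Theorem~\ref{balls} gives a $\delta_k$-modification $\psi_k$ in $O_k$, with smooth clusters $P_k$ and $Q_k$. Choose $P_k^+\subset O_k$ and $Q_k^+\subset\psi_k(O_k)$ so close to these that they satisfy the same diameter and volume bounds. Let $a_{k,r}$ and $b_{k,r}$ be the resulting squeezes. For all small $r\ge0$, the uniform distances satisfy
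\begin{equation}\label{close}
d\big(b_{k,r}\psi_ka_{k,r}^{-1},\,\psi_{k-1}\big)\le3\delta_k,\qquad
d\big(a_{k,r}\psi_k^{-1}b_{k,r}^{-1},\,\psi_{k-1}^{-1}\big)\le3\delta_k,
\end{equation}
since the modification and the two squeezes each contribute at most $\delta_k$. The first two maps agree outside $O_k$, and the last two outside $\psi_{k-1}(O_k)$.

By \eqref{bounds}, there is a number $\Lambda_k\ge1$ bounding the Lipschitz constants of
$$A_k=a_{1,r_1}\circ\cdots\circ a_{k,r_k}\qquad\text{and}\qquad B_k=b_{1,r_1}\circ\cdots\circ b_{k,r_k}$$
for all choices of small parameters $r_1,\dots,r_k>0$. (We let $A_0$ and $B_0$ be identity maps.) Choose an open neighborhood $O_{k+1}$ of $\Sing\psi_k$ with
$$\overline{O}_{k+1}\subset\Int P_k\cup\psi_k^{-1}(\Int Q_k)\subset O_k.$$
Then choose $\delta_{k+1}$ so small that
\begin{equation}\label{sum}
3\Lambda_k^4\,\delta_{k+1}\le2^{-k-2}\ep,
\end{equation}
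and so that the $4\delta_{k+1}$-neighborhoods of the compact sets
\begin{equation}\label{margin}
\psi_k\big(\overline{O}_{k+1}-\Int P_k\big)\qquad\text{and}\qquad \overline{O}_{k+1}-\psi_k^{-1}(\Int Q_k)
\end{equation}
lie in $Q_k$ and $P_k$, respectively. This completes the induction.

\smallskip
\emph{The limit.} For any choice of the parameters $r_k>0$, define $f_k=B_k\psi_kA_k^{-1}$. Since
$$f_k=B_{k-1}\circ\big(b_{k,r_k}\psi_ka_{k,r_k}^{-1}\big)\circ A_{k-1}^{-1},$$
it follows from \eqref{close} and \eqref{sum} that $d(f_k,f_{k-1})$ and $d(f_k^{-1},f_{k-1}^{-1})$ are both at most $3\Lambda_{k-1}\delta_k\le2^{-k-1}\ep$. Thus $f_k$ and $f_k^{-1}$ both converge uniformly, and their limits are inverse to each other. We obtain a homeomorphism $f$ within $\ep$ of $\varphi$ and equal to it outside $O$.

All stages after the $k^{\rm th}$ take place in $O_{k+1}$ and its image under $\psi_k$. Hence $f$ agrees with $f_k$, and is a local diffeomorphism, outside $A_k(\overline{O}_{k+1})$. This set lies in $A_{k-1}\big(P_k^+\cup\psi_k^{-1}(Q_k)\big)$, so its volume is at most $\Lambda_{k-1}^4\delta_k$, which tends to 0. Therefore $\Sing f$ has measure zero. By symmetry, so does $\Sing f^{-1}$.

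\smallskip
\emph{The parameters.} Let
$$G_k=b_{k,0}\,\psi_k\,a_{k,0}^{-1},\qquad F_k=B_{k-1}G_kA_{k-1}^{-1}.$$
By Lemma~\ref{squeeze}(a), these maps lie in $W^{1,p}_{\rm loc}$ for all $p<4$. Note that $G_k$ involves none of the parameters, and $F_k$ involves only $r_1,\dots,r_{k-1}$. By \eqref{close} with $r=0$, $F_k$ is within $3\Lambda_{k-1}\delta_k$ of $f_{k-1}$, so $F_k\to f$ almost everywhere.

The map $G_{k+1}$ agrees with $\psi_k$ outside $O_{k+1}$, sends $O_{k+1}$ into $\psi_k(O_{k+1})$, and is within $3\delta_{k+1}$ of $\psi_k$. By the condition on the first set in \eqref{margin}, Lemma~\ref{squeeze}(b) applies to $\psi_k$ with $g=G_{k+1}$ and $O'=O_{k+1}$. It gives
$$b_{k,r}\,G_{k+1}\,a_{k,r}^{-1}\longrightarrow G_k\quad\text{in } W^{1,p}\text{ as } r\to0.$$
Suppose $r_1,\dots,r_{k-1}$ have been chosen. Then $A_{k-1}$ and $B_{k-1}$ are fixed, compactly supported diffeomorphisms, so composing with them is continuous in $W^{1,p}$. Thus for all sufficiently small $r_k$,
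$$\|F_{k+1}-F_k\|_{W^{1,p_k}}<2^{-k},\qquad\text{where } p_k=4-1/k.$$
Using the second set in \eqref{margin}, we obtain the same estimate for the maps
$$F_k^*=A_{k-1}\circ\big(a_{k,0}\,\psi_k^{-1}\,b_{k,0}^{-1}\big)\circ B_{k-1}^{-1},$$
which converge almost everywhere to $f^{-1}$. Choose each $r_k$ so that both estimates hold. Then $F_k$ and $F_k^*$ are Cauchy sequences in $W^{1,p}$ for every $p<4$. Hence $f$ and $f^{-1}$ lie in $W^{1,p}_{\rm loc}$, proving Theorem~\ref{dense}.\qed

\smallskip
To prove Theorem~\ref{Main}, it suffices to treat the ball $\Omega$ of Section~4, since we can rescale the result into any open set and extend it by the identity. Apply Theorem~\ref{dense} to the homeomorphism $\varphi_0$ of Proposition~\ref{barrier}, with $O$ a neighborhood of its support whose closure lies in $\Omega$. The resulting $f$ preserves orientation, so it satisfies (a). If $\ep$ is sufficiently small, it satisfies (b) and (c) by Proposition~\ref{obstruct}.\qed

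\section{Further observations}

The counterexamples can be made arbitrarily close to the identity. Extend $f$ by the identity over $\real^4$. The rescalings $x\mapsto sf(x/s)$ have the same properties as $f$, and converge to the identity as $s\to0$, both uniformly and in $W^{1,p}$ for each $p<4$. Thus no smallness assumption in these norms can restore a positive answer to Question~\ref{Q}. The obstruction is also stable: by Proposition~\ref{obstruct}, it applies to all Sobolev homeomorphisms in a uniform neighborhood of $\varphi_0$.

Both ends of our range of exponents have a geometric source. The lower bound 2 is the dimension of the sphere on which the obstruction is read. The upper bound 4 enters only in Lemma~\ref{squeeze}, where shrinking a ball of the domain must reduce the energy. Shrinking in the target alone is not enough, as we noted before Theorem~\ref{balls}. By Proposition~\ref{obstruct}, a counterexample for some $p\ge4$ would follow if $\varphi_0$ were a uniform limit of $W^{1,p}$ homeomorphisms. We do not know whether it is.

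\end{document}
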